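\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern,amsmath,amssymb,mathrsfs}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbf A}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\F}{{\mathbf F}}
\renewcommand{\P}{{\mathbf P}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sP}{\mathscr{P}}
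\newcommand{\sO}{\mathscr{O}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\mmu}{\boldsymbol{\mu}}
\renewcommand{\emptyset}{\varnothing}

\title{Noether's problem is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether Noether's problem over $\Q$ has a positive answer for a given finite group. The same holds for stable rationality and for the existence of a generic polynomial, and over every field of characteristic $0$ which is finitely generated, real closed or algebraically closed. The groups involved are subgroups of powers of the dihedral group of order $8$, and the unramified cohomology of their fields of invariants is universally trivial in all degrees. The proof attaches a finite $2$-group to any projective scheme over $\Z[x_1,\dots,x_e]$. Its field of invariants is rational if the scheme has a rational point in characteristic $0$, and is not retract rational if the scheme has none in characteristic $2$.
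\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a finite group $G$ and a field $F$, let $F(G)$ be the subfield of $F(x_g:g\in G)$ fixed by the regular action of $G$. Noether's problem asks whether $F(G)$ is rational, that is, purely transcendental over $F$. One may also ask whether it is stably rational or retract rational. When $F$ is infinite, the last and weakest of these properties holds if and only if $G$ has a generic polynomial over $F$, by work of Saltman and DeMeyer \cite{saltmanretract,demeyer}.

Swan \cite{swan} found the first negative answer over $\Q$. Soon afterwards, Lenstra \cite{lenstra} solved the problem for all abelian groups, by a criterion which over $\Q$ can be tested in finitely many steps. For non-abelian groups, the main tool has been unramified cohomology \cite{CTO}. Saltman \cite{saltmannoether} used it in degree two to obtain negative answers over $\C$. Bogomolov \cite{bogomolov} and Peyre \cite{peyre} then described the obstructions of degrees two and three in terms of the cohomology of $G$. Lagarde \cite{lagarde} has recently given a formula in degree three over an arbitrary field. He deduces from it a negative answer over $\Q$ for the generalised quaternion groups of order at least $16$, as well as an algorithm over finite fields. In the positive direction, a solution for all alternating groups has just appeared \cite{alternating}.

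Behind these results lies the question of whether Lenstra's theorem has a counterpart for all finite groups: is there an effective criterion, cohomological or not, which tells from $G$ whether $F(G)$ is rational? We prove that there is none.

\subsection{Main results} Our results follow from a general way of producing finite groups out of projective schemes, which is described in \S\ref{introconstruction}.

\subsubsection{Applications of the construction} Let $D_8$ be the dihedral group of order $8$. A subgroup of a power of $D_8$ has nilpotency class at most $2$ and exponent dividing $4$.

\begin{thm}[Theorem \ref{undecidable}]\label{introA}
Let $F$ be a field of characteristic $0$ which is finitely generated over $\Q$, real closed or algebraically closed. There is an algorithm which attaches to every Turing machine $\mathsf M$ a subgroup $G$ of a finite power of $D_8$ such that:
\begin{enumerate}
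\item[(i)] if $\mathsf M$ halts, then $F(G)$ is rational over $F$;
\item[(ii)] if $\mathsf M$ does not halt, then $F(G)$ is not retract rational over $F$;
\item[(iii)] in both cases, $G$ has universally trivial unramified cohomology in all degrees.
\end{enumerate}
\end{thm}

\begin{cor}\label{introcor}
Let $F$ be as above, for instance $\Q$, $\R$ or $\C$. None of the following properties of a finite $2$-group $G$ can be decided by an algorithm: $F(G)$ is rational; $F(G)$ is stably rational; $G$ has a generic polynomial over $F$.
\end{cor}

It also follows that, if ZFC is consistent, there is a finite group for which Noether's problem over $\Q$ has a negative answer that ZFC cannot prove; see Corollary \ref{consequences}.

Decision problems for arbitrary varieties are surveyed in \cite{poonen}. Noether's problem differs from them in that its input has no coefficients in which one could write a Diophantine equation. To our knowledge, no undecidability result was available for it over any field.

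\subsubsection{A general construction}\label{introconstruction} Let $x=(x_1,\dots,x_e)$ be a tuple of indeterminates.

\begin{thm}[Theorem \ref{main}]\label{introB}
There is an algorithm which attaches to every closed subscheme $Z\subset\P^n_{\Z[x]}$ a subgroup $G$ of a finite power of $D_8$ such that:
\begin{enumerate}
\item[(i)] if $F$ has characteristic $0$ and $Z(F(x))\ne\emptyset$, then $F(G)$ is rational;
\item[(ii)] if $F$ is a finite extension of $\Q_2$ with residue field $\kappa$ and $F(G)$ is retract rational, then $Z(\kappa(x))\ne\emptyset$.
\end{enumerate}
\end{thm}

We consider varieties which parametrise finitely many similitudes between diagonal bilinear forms, all with the same multiplier. The entries of the forms are monomials in parameters $\tau_i$ and $1+\tau_i$. In characteristic $0$, such a variety is stably birational to a linear quotient by a $2$-group. In characteristic $2$, a vector in an anisotropic bilinear space is determined by its length. All the similitudes are then governed by a single vector, on which we can impose arbitrary homogeneous equations.

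We impose the equations of a join of two schemes. The first contains a large linear space as soon as $Z$ has a point, which gives (i). The second comes from the Fermat quintic surface, and it keeps the parameters constant along rational curves through a suitable point. If $Z$ has no point in characteristic $2$, that point is alone in its $R$-equivalence class, which gives (ii).

To deduce Theorem \ref{introA}, we need a form of Hilbert's tenth problem for projective schemes in which solutions are constructed in characteristic $0$ and excluded in characteristic $2$. This is Theorem \ref{diophantine}.

Several ingredients have a history. Reduction to characteristic $p$ as a source of irrationality is due to Koll\'ar \cite{kollarhyp}, and the specialisation of $R$-equivalence to Madore and Koll\'ar (see \cite{kollarspec}). Fiammengo and L\"uders \cite{FL} have recently shown that $R$-equivalence can detect the irrationality of rationally connected varieties which have a decomposition of the diagonal. The link between groups of class $2$ and relations among symbols goes back to \cite{saltmannoether}. In \S\ref{sectiondiophantine}, we adapt the method of Kim and Roush \cite{kimroush} and of Eisentr\"ager \cite{eisentraeger}, who encode arithmetic over function fields of complex surfaces by means of points on elliptic curves and the isotropy of forms.

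\subsection{Notation and conventions} An integral variety $X$ over $F$, or its function field, is \emph{retract rational} if the identity of some dense open subset of $X$ factors through an open subset of an affine space. This property is a stable birational invariant. It is preserved by extensions of $F$ and descends to some finitely generated subfield of definition. A \emph{point} of a scheme over a ring always means a point with values in an algebra over that ring.

We use two classical facts. The \emph{no-name lemma} says that if $V$ and $W$ are representations of $G$ with $V$ faithful, then $F(V\oplus W)^G$ is purely transcendental over $F(V)^G$. The \emph{Lang--Nishimura lemma} says that a proper $F$-scheme has an $F$-point if it has a point over the function field of an integral $F$-variety with a smooth $F$-point.

We say that $G$ has \emph{universally trivial unramified cohomology in all degrees} if the map
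\[\rmH^i(L,\mmu_n^{\otimes j})\longrightarrow \rmH^i_\nr(L(G)/L,\mmu_n^{\otimes j})\]
is bijective for every field $L$ of characteristic $0$ and all $i$, $j$ and $n$.

A \emph{form} is a symmetric bilinear form on a free module of finite rank, unless it is called cubic. We use the same letter for a form and its underlying module. The \emph{length} of a vector $v$ for a form $\Phi$ is $\Phi(v,v)$. For a set $S$ of indices, we write $\tau^S=\prod_{i\in S}\tau_i$. Elements $\tau_i$ of a field $k$ of characteristic $2$ are \emph{$2$-independent} if the $\tau^S$ are linearly independent over $k^2$.

\section{Preliminaries}

\subsection{Retract rationality and $R$-equivalence} For a proper scheme over a field $K$, \emph{$R$-equivalence} is the equivalence relation on $K$-points generated by $\gamma(0)\sim\gamma(\infty)$, where $\gamma$ runs over the $K$-morphisms from $\P^1_K$. The next two lemmas are well known. We recall their proofs because we shall apply them to singular and reducible schemes.

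\begin{lem}\label{specialisation}
Let $\sX$ be a proper scheme over a discrete valuation ring $\mathfrak o$ with fraction field $K$ and residue field $k$. If two points of $\sX(K)$ are $R$-equivalent, then so are their reductions in $\sX(k)$.
\end{lem}
\begin{proof}
A morphism $\P^1_K\to\sX_K$ extends to a model obtained from $\P^1_{\mathfrak o}$ by successively blowing up closed points of the special fibre \cite[Tag 0AHI]{stacks}. It suffices to show that all $k$-points of the special fibre of such a model are $R$-equivalent. This follows by induction. Blowing up a non-rational point creates no $k$-point. Blowing up a $k$-point creates a copy of $\P^1_k$, which meets at a $k$-point the strict transform of each $\P^1_k$ through the centre.
\end{proof}

\begin{lem}\label{Rtrivial}
Let $X$ be a smooth retract rational variety over a field $F$, and let $X\to\sX$ be a morphism to a proper $F$-scheme. For every extension $K$ of $F$, the image of $X(K)$ lies in a single $R$-equivalence class of $\sX(K)$.
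\end{lem}
\begin{proof}
Let $U\to W\to U$ be a factorisation of the identity, with $U\subset X$ and $W\subset\A^n$ dense and open. Any two points of $U(K((s)))$ have $R$-equivalent images in $\sX$, since their images in $W$ lie on a line. As $X$ is smooth, each of its $K$-points is the reduction of a $K[[s]]$-point whose generic point lies in $U$. We conclude by Lemma \ref{specialisation}.
\end{proof}

\subsection{The Fermat quintic}\label{quintic} Let $Y\subset\P^3_\Z$ be the surface $s_0^5+s_1^5+s_2^5+s_3^5=0$. It is smooth over $\Z[1/5]$, with canonical bundle $\sO(1)$. Let $C\subset\P^2_{\Z[\tau]}$ be the curve
\[(1+\tau^5)s_1^5+s_2^5+s_3^5=0.\]
It maps to $Y$ by $(s_1:s_2:s_3)\mapsto(\tau s_1:s_1:s_2:s_3)$. If $\kappa$ has characteristic $2$, then $C_{\kappa(\tau)}$ is smooth, has function field $\kappa(Y)$, and has the rational point $(1:\tau:1)$.

\begin{lem}\label{rigid}
Let $\kappa$ be a field of characteristic $2$, let $k$ be a separable extension of $\kappa(Y)$, and let $s\in Y(k)$ be the generic point. Every $k$-morphism $\gamma:\P^1_k\to Y_k$ with $\gamma(0)=s$ is constant.
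\end{lem}
\begin{proof}
A $\kappa$-derivation of $\kappa(Y)$ extends to $k$. It then extends to the structure sheaf of $\P^1_\kappa\times_\kappa\Spec(k)$, acting through the second factor. Composing with $\gamma^*$, we get a global section of $\gamma^*T_Y$ whose value at $0$ is the given derivation. These values span the fibre at $0$. Hence $\det(\gamma^*T_Y)=\gamma^*\sO(-1)$ has a non-zero section, and $\gamma$ has degree $0$.
\end{proof}

\subsection{Varieties of similitudes} Fix $N\ge1$ and let
\[\Lambda:=\Z\big[\tau_i^{\pm1},\,(1+\tau_i)^{-1}\ :\ 0\le i<N\big].\]
A \emph{monomial} is an element of the subgroup of $\Lambda^*$ generated by the $\tau_i$ and the $1+\tau_i$. A form over $\Lambda$ is \emph{monomial} if it is given with an orthogonal basis whose vectors have monomial lengths.

\begin{defn}
A \emph{system} $\sS$ is a finite non-empty family of pairs $(\chi_j,\Phi_j)$ of monomial forms such that $1\le d_j:=\mathrm{rk}(\chi_j)<\mathrm{rk}(\Phi_j)$. We put $r(\sS):=\sum_j d_j(d_j+1)/2$ and $H(\sS):=\bigoplus_j\Hom(\chi_j,\Phi_j)$. We denote by $X(\sS)$ the $\Lambda$-scheme of pairs $(y,f)$, with $y$ invertible and $f=(f_j)\in H(\sS)$, such that
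\begin{equation}\label{similitude}
\Phi_j(f_ja,f_ja')=y\,\chi_j(a,a')\qquad\text{for all $j$, $a$ and $a'$.}
\end{equation}
\end{defn}

Over a field of characteristic $0$, the fibres of the function $y$ are homogeneous spaces of $\prod_j\mathrm{SO}(\Phi_j)$, by Witt's theorem and the inequality on ranks. Thus $X(\sS)_\Q\to\Spec(\Lambda_\Q)$ is smooth with geometrically integral fibres. The following criterion is an instance of the classical projection of an intersection of quadrics from a linear subspace.

\begin{lem}\label{projection}
Let $K$ be a field of characteristic $0$ over $\Lambda$. Suppose that there is a non-degenerate form $\psi$ over $K$, of rank $m>r(\sS)$, such that $\chi_j\otimes\psi$ is a subform of $\Phi_j$ over $K$ for every $j$. Then $X(\sS)_K$ is rational over $K$.
\end{lem}
\begin{proof}
Let $H:=H(\sS)\otimes K$. Let $\Sigma$ be the $K$-vector space of families $(\sigma_j)$, where $\sigma_j$ is a form on the space underlying $\chi_j$. It has dimension $r(\sS)$ and contains $\chi:=(\chi_j)$. Define a symmetric bilinear map $b:H\times H\to\Sigma$ by
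\[b(f,f')_j(a,a'):=\Phi_j(f_ja,f'_ja')+\Phi_j(f'_ja,f_ja').\]
Let $X'\subset H$ be defined by $b(f,f)\in K\chi$, and write $b(f,f)=2y(f)\chi$ on $X'$. Then $X(\sS)_K$ is the open subset $\{y\ne0\}$ of $X'$.

For $\lambda\in\psi$, let $\iota\lambda\in H$ be the family of maps $a\mapsto a\otimes\lambda$. We have $b(\iota\lambda,\iota\lambda')=2\psi(\lambda,\lambda')\chi$. For $f\in H$, the condition $f+\iota\lambda\in X'$ is therefore the affine-linear equation
\[2b(\iota\lambda,f)\equiv-b(f,f)\pmod{K\chi}\]
in $\lambda$. Let $\Omega\subset H/\iota(\psi)$ be the open subset on which its linear part $\psi\to\Sigma/K\chi$ is surjective. The inverse image $X'_\Omega$ of $\Omega$ in $X'$ is an affine bundle over $\Omega$. As $X(\sS)_K$ is integral, it remains to prove that it meets $X'_\Omega$.

Let $e_1,\dots,e_m$ be an orthogonal basis of $\psi$, and choose $\sigma^1,\dots,\sigma^m$ spanning $\Sigma$ with $\sigma^m=0$. Let $u_{ij}$ be the self-adjoint endomorphism of $\chi_j$ such that $\sigma^i_j(a,a')=2\psi(e_i,e_i)\chi_j(u_{ij}a,a')$. Put $f_j(a):=\sum_iu_{ij}a\otimes e_i$. Then $b(\iota e_i,f)=\sigma^i$, so the class of $f$ lies in $\Omega$. Choose $f'\in X'$ above it. Since $b(\iota e_m,f')\in K\chi$, the line $f'+s\,\iota e_m$ lies in $X'_\Omega$. On this line, $y$ is a polynomial in $s$ with leading term $\psi(e_m,e_m)s^2$, so it is not identically zero.
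\end{proof}

\section{Main theorem}

\subsection{Elementary equations} For $J\subset\{1,\dots,N-1\}$, let $V_J$ be the free $\Lambda$-module with coordinates $v_S$ indexed by the subsets $S$ of $J$. We equip it with the form
\[\pi_J:=\bigotimes_{i\in J}\langle1,\tau_i\rangle,\qquad \pi_J(v,w)=\sum_{S\subset J}\tau^Sv_Sw_S.\]
We abbreviate $S\cup\{i\}$ to $Si$, and use this notation only when $i\notin S$. Assume that $1,2\in J$.

\begin{defn}
An \emph{elementary linear equation} on $V_J$ is one of
\[v_S=0,\qquad v_S-v_{Si}=0,\qquad v_S+\tau_iv_{Si}=0,\qquad v_S-v_{S1}-v_{S2}+v_{S12}=0.\]
An \emph{elementary quadratic equation} is an equation $m_S(v,v)=0$, where $S\subset J\setminus\{1,2\}$ and
\[m_S(v,w):=\tau^S(v_Sw_{S12}-v_{S1}w_{S2}).\]
\end{defn}

\begin{lem}\label{hyperplane}
The solutions of an elementary linear equation form a direct summand of $V_J$ on which $\pi_J$ is monomial.
\end{lem}
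\begin{proof}
The form $\langle1,\tau_i\rangle$ has two monomial orthogonal bases. One is the standard basis, with coordinates $v_0$ and $v_1$. The other consists of $(1,1)$ and $(\tau_i,-1)$, of lengths $1+\tau_i$ and $\tau_i(1+\tau_i)$. Its coordinates are unit multiples of $v_0+\tau_iv_1$ and $v_0-v_1$. Each elementary linear equation thus expresses the vanishing of one coordinate in a tensor product of such bases.
\end{proof}

\begin{prop}\label{circuit}
Let $Z\subset\P^n_{\Z[x_1,\dots,x_e]}$ be a closed subscheme, viewed over $\Lambda$ by $x_i\mapsto\tau_{i+2}$. For any $J=\{1,\dots,l\}$ with $l$ above a computable bound, one can compute a set of elementary equations on $V_J$ and a homogeneous polynomial map $\Lambda^{n+1}\to V_J$ with the following property. For every field $L$ over $\Lambda$, this map induces a bijection from $Z(L)$ to the set of solutions of the equations in $\P(V_J)(L)$.
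\end{prop}
\begin{proof}
Without changing its points over fields, we may assume that $Z$ is defined by equations of the same degree $d\ge1$. The image of the $d$-th Veronese embedding is cut out by equations $z_az_{a'}=z_bz_{b'}$, and $Z$ is cut out in it by linear forms with coefficients in $\Z[x]$. Introduce a variable equal to $0$, and one variable for each step in the evaluation of these linear forms by additions, subtractions and multiplications by $-x_i$. We obtain variables $(z_a)_{a\in A}$ and equations of the shapes
\[z_a=0,\qquad z_a+\tau_iz_b=0,\qquad z_a-z_b-z_{b'}+z_{a'}=0,\qquad z_az_{a'}-z_bz_{b'}=0,\]
whose non-zero solutions up to scalars correspond to the points of $Z$.

Let $D\subset J$ consist of $1,\dots,e+2$ and of one further index $i_\varepsilon$ for each of these equations $\varepsilon$. Identify $A$ with a subset of $J\setminus D$. We impose the following elementary equations.
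\begin{enumerate}
\item[(a)] For each $\varepsilon$, the elementary equation of the same shape with $S=\{i_\varepsilon\}$. We call the subsets of $D$ which index its terms the \emph{ports} of $\varepsilon$, and label each port by the corresponding element of $A$. Distinct equations have no port in common.
\item[(b)] For each $a\in A$, the equations $v_{Sa}=v_{Sai}$ for all $S\subset D$ and $i\in D\setminus S$.
\item[(c)] For each port $S$ with label $a$, the equation $v_S=v_{Sa}$.
\item[(d)] The vanishing of all coordinates which have not yet appeared.
\end{enumerate}
By (b), the coordinate $z_a:=v_{Sa}$ does not depend on $S\subset D$. By (c) and (d), the vector $v$ is determined by the $z_a$. Finally, (a) says that the $z_a$ satisfy the original equations.
\end{proof}

\subsection{The system attached to a projective scheme}\label{system} Let $Z$ be as in Proposition \ref{circuit}. We apply that proposition, with the same set $J$, to $Z$ and to the curve $C$ of \S\ref{quintic}, whose parameter thus becomes $\tau_3$. We refer to the two resulting sets of elementary equations as the \emph{$Z$-equations} and the \emph{$C$-equations}.

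Write $\{0,\dots,N-1\}=\{0\}\sqcup J\sqcup T$, where the size of $T$ will be chosen shortly. Let $V:=V_{J\cup T}$ and $\pi:=\pi_{J\cup T}$. We view $v\in V$ as a family $(v^U)_{U\subset T}$ of elements of $V_J$, so that
\[\pi(v,w)=\sum_{U\subset T}\tau^U\pi_J(v^U,w^U).\]
To each linear equation $\ell=0$ we attach a submodule $W\subset V$, and to each quadratic equation $m_S(v,v)=0$ a bilinear map $M:V\times V\to\Lambda$, as follows:
\begin{align*}
&\text{for the $C$-equations,}&W&=\{v:\ell(v^\emptyset)=0\},&M(v,w)&=m_S(v^\emptyset,w^\emptyset);\\
&\text{for the $Z$-equations,}&W&=\{v:\ell(v^U)=0\ \text{for all } U\ne\emptyset\},&M(v,w)&=\sum_{U\ne\emptyset}\tau^Um_S(v^U,w^U).
\end{align*}
By Lemma \ref{hyperplane}, each $W$ is a direct summand and $\pi|_W$ is monomial. Put $c:=(1+\tau_0)/(\tau_1\tau_2)$ and define a form on $V\oplus V$ by
\[\Phi_M\big((v,v'),(w,w')\big):=\pi(v,w)+c\,\pi(v',w')+M(v,w')+M(w,v').\]
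In the standard basis, $\Phi_M$ is an orthogonal sum of monomial forms of rank one and of the blocks
\[\tau^S\tau^U\begin{pmatrix}1&1\\1&c\tau_1\tau_2\end{pmatrix}\qquad\text{and}\qquad\tau^S\tau^U\begin{pmatrix}\tau_1&-1\\-1&c\tau_2\end{pmatrix}.\]
Both matrices have a monomial first entry and determinant $c\tau_1\tau_2-1=\tau_0$. Hence $\Phi_M$ is monomial.

Let $\sS$ be the system formed by the pair $(\langle1\rangle,\pi)$, the pairs $(\langle1\rangle,\pi|_W)$ and the pairs $(\langle1,c\rangle,\Phi_M)$. The number $r(\sS)$ does not depend on $T$. We choose $T$ such that
\begin{equation}\label{choiceT}2^{|T|}-1>r(\sS).\end{equation}
For $0\le i<N$, let $\sS_i$ be deduced from $\sS$ by the substitution $\tau_l\mapsto\tau_{l+i-3}$, with indices taken modulo $N$. The curve which appears in $\sS_i$ thus has parameter $\tau_i$. We finally let
\begin{equation}\label{defX}X:=\big(X(\sS_0)\times_\Lambda\dots\times_\Lambda X(\sS_{N-1})\big)\otimes\Q.\end{equation}
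This is a smooth and geometrically integral variety over $\Q$.

\subsection{Statement of the main theorem}

\begin{thm}\label{main}
Let $Z\subset\P^n_{\Z[x]}$ be a closed subscheme and let $X$ be the variety \eqref{defX}. From equations for $Z$, one can compute a subgroup $G$ of a finite power of $D_8$ such that $\Q(G)$ is isomorphic to a purely transcendental extension of $\Q(X)$. Moreover:
\begin{enumerate}
\item[(i)] if $F$ has characteristic $0$ and $Z(F(x))\ne\emptyset$, then $F(G)$ is rational;
\item[(ii)] if $F$ is a finite extension of $\Q_2$ with residue field $\kappa$ and $F(G)$ is retract rational, then $Z(\kappa(x))\ne\emptyset$;
\item[(iii)] if $Z$ has a point over an extension of $\Q(x)$ of odd degree, then $G$ has universally trivial unramified cohomology in all degrees.
\end{enumerate}
\end{thm}

\section{Proof of the main theorem}

\subsection{From similitudes to finite groups}

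\begin{prop}\label{group}
Let $X$ be a fibre product over $\Lambda_\Q$ of finitely many varieties of the form $X(\sS)_\Q$. One can compute a subgroup $G$ of a finite power of $D_8$ such that $\Q(G)$ is isomorphic to a purely transcendental extension of $\Q(X)$.
\end{prop}
\begin{proof}
Consider pairs $(K,A)$, where $K$ is a field and $A\subset K^*$ is a finitely generated subgroup. A \emph{model} of $(K,A)$ consists of a subgroup $G$ of a power of $D_8$, a faithful $\Q$-representation $\rho$ of $G$, and an embedding $K\subset\Q(\rho)^G$, subject to two conditions: $\Q(\rho)^G$ is purely transcendental over $K$, and each $a\in A$ is a square in $\Q(\rho)$. The action of $G$ on $\sqrt a$ then defines a character of $G$ with values in $\{\pm1\}$. The pair $(\Q,1)$ has a trivial model. Given a model of $(K,A)$, we construct models of five other pairs.

\smallskip
(1) \emph{The pair $(K(t),\langle A,t\rangle)$, where $t$ is an indeterminate.} Take $G\times\{\pm1\}$ acting on $\rho\oplus\Q$, and let $t$ be the square of the new coordinate.

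\smallskip
(2) \emph{The pair $(K',A)$, where $K'$ is the function field of the conic $au^2+bv^2=d$ and $a,b,d\in A$.} Let $D_8$ act on $\Q^2$ by signed permutations of the coordinates $p$ and $q$. The field of invariants of its centre is generated by
\[\theta=p^2+q^2,\qquad \xi=(p^2-q^2)/\theta,\qquad\eta=2pq/\theta,\]
with the single relation $\xi^2+\eta^2=1$. The action on $\xi$ and $\eta$ identifies $D_8/\{\pm1\}$ with $\{\pm1\}^2$. Map $G$ to $\{\pm1\}^2$ by the characters attached to $d/a$ and $d/b$. Let $G':=G\times_{\{\pm1\}^2}D_8$ act on $\rho\oplus\Q^2$. The elements $u=\xi\sqrt{d/a}$ and $v=\eta\sqrt{d/b}$ are invariant and satisfy $au^2+bv^2=d$. The field fixed by the kernel of $G'\to G$ is $\Q(\rho)(u,v,\theta)$. The field fixed by $G'$ is therefore $\Q(\rho)^G(u,v,\theta)$, which is purely transcendental over $K'$.

\smallskip
(3) \emph{The pair $(K(w),\langle A,a+bw^2\rangle)$, where $a,b\in A$ and $w$ is an indeterminate.} Apply (1), and then (2) to the conic $au^2+bv^2=t$. The resulting field is $K(u,v)=K(w)(u)$ with $w=v/u$, and $a+bw^2=t/u^2$.

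\smallskip
(4) \emph{The pair $(K(\tau),\langle A,\tau,1+\tau\rangle)$, where $\tau$ is an indeterminate.} Apply (1), and then (3) to $1+tw^2$. With $\tau=tw^2$, we have $K(t,w)=K(\tau)(w)$.

\smallskip
(5) \emph{A pair $(K',A')$ with $A\subset A'$, where $K'$ is the function field of an affine quadric $a_1u_1^2+\dots+a_nu_n^2=d$ with $n\ge2$ and $a_i,d\in A$, such that the orthogonal complement of the generic vector $u$ has a diagonalisation with entries in $A'$.} Put $w_i=u_i/u_1$ and $s_i=a_1+a_2w_2^2+\dots+a_iw_i^2$ for $i<n$, and put $s_n=d$. Apply (3) successively to $s_2,\dots,s_{n-1}$, and then (2) to the conic $s_{n-1}u_1^2+a_nu_n^2=d$. Over $K'$, we have $\langle s_{i-1},a_i\rangle\simeq\langle s_i,s_{i-1}a_is_i\rangle$ for $2\le i\le n$. By Witt cancellation, $u^\perp$ is isometric to the diagonal form with entries $s_{i-1}a_is_i$.

\smallskip
Starting from $(\Q,1)$, we adjoin the $\tau_i$ by (4) and the multipliers $y$ by (1). We then adjoin the images under the $f_j$ of the basis vectors of the $\chi_j$, one at a time. Each of them is the generic vector of prescribed length in the orthogonal complement of its predecessors in $\Phi_j$. This complement has rank at least $2$, so (5) applies. We arrive at a model $(G_0,\rho)$ of a pair whose field is $\Q(X)$. Each step only requires forming products of known characters and fibre products, so $G_0$ and $\rho$ are computable.

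Let $n:=\dim\rho$ and $G:=G_0\times\{\pm1\}^n$. The regular representation of $G$ contains the faithful representation $\Q[G_0]\oplus\Q^n$, so $\Q(G)$ is purely transcendental over $\Q(G_0)(t_1,\dots,t_n)$. By the no-name lemma again, the latter field is isomorphic to $\Q(\Q[G_0]\oplus\rho)^{G_0}$, which is purely transcendental over $\Q(\rho)^{G_0}$.
\end{proof}

\subsection{Rationality in characteristic $0$} We return to the notation of \S\ref{system}.

\begin{prop}\label{positive}
Let $K$ be a field containing $\Lambda$ over which $\pi_J$ is anisotropic. If $Z(K)\ne\emptyset$, then $X(\sS)_K$ is rational over $K$.
\end{prop}
\begin{proof}
Let $z\in V_J\otimes K$ be a non-zero solution of the $Z$-equations. Let $\psi$ be the diagonal form with entries $\pi_J(z,z)\tau^U$ for $\emptyset\ne U\subset T$. It is non-degenerate of rank $2^{|T|}-1$. For $\lambda=(\lambda_U)\in\psi$, define $v_\lambda\in V\otimes K$ by $v_\lambda^\emptyset=0$ and $v_\lambda^U=\lambda_Uz$. Then $v_\lambda$ lies in every $W\otimes K$, and
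\[\pi(v_\lambda,v_{\lambda'})=\psi(\lambda,\lambda'),\qquad M(v_\lambda,v_{\lambda'})=0\quad\text{for every }M.\]
Hence $\lambda\mapsto v_\lambda$ embeds $\psi$ into $\pi$ and into each $\pi|_W$, and $(\lambda,\lambda')\mapsto(v_\lambda,v_{\lambda'})$ embeds $\langle1,c\rangle\otimes\psi$ into each $\Phi_M$. By \eqref{choiceT}, Lemma \ref{projection} applies.
\end{proof}

\subsection{Similitudes in characteristic $2$} Call a vector $v$ of $V$, with coordinates in some $\Lambda$-algebra, \emph{admissible} if it lies in every $W$ and satisfies $M(v,v)=0$ for every $M$. An admissible vector gives a solution $f(v)$ of \eqref{similitude} with $y=\pi(v,v)$. Namely, we send the basis vector of each $\langle1\rangle$ to $v$, and the two basis vectors of each $\langle1,c\rangle$ to $(v,0)$ and $(0,v)$. In characteristic $2$ there are no other solutions:

\begin{lem}\label{unique}
Let $k$ be a field of characteristic $2$ over $\Lambda$ in which $\tau_0,\dots,\tau_{N-1}$ are $2$-independent. If $y\in k$ and $f\in H(\sS)\otimes k$ satisfy \eqref{similitude}, then $f=f(v)$ for an admissible vector $v$.
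\end{lem}
\begin{proof}
The map $q(v,v'):=\pi(v,v)+c\,\pi(v',v')$ is additive on $(V\oplus V)\otimes k$. Since $c\notin k^2(\tau_1,\dots,\tau_{N-1})$, the elements $\tau^S$ and $c\tau^S$ for $S\subset J\cup T$ are linearly independent over $k^2$. Thus $q$ is injective. Moreover, $q(v,v')$ is the length of $(v,v')$ for every $\Phi_M$, because $2M(v,v')=0$.

Let $v$ be the image of the basis vector for the pair $(\langle1\rangle,\pi)$. Then $y=q(v,0)$ and $cy=q(0,v)$. By injectivity, the vector of length $y$ which $f$ provides in $W\otimes k$ is $v$. Likewise, the vectors of lengths $y$ and $cy$ which it provides in $\Phi_M$ are $(v,0)$ and $(0,v)$. Their orthogonality means that $M(v,v)=0$.
\end{proof}

\begin{lem}\label{leading}
Let $\kappa$ be a field and let $k_0:=\kappa(\tau_0,\dots,\tau_{N-1})$. Let $k$ be the function field of an integral $k_0$-variety with a smooth rational point. If some admissible vector over $k$ has $v^U\ne0$ for some $U\ne\emptyset$, then $Z(\kappa(x))\ne\emptyset$.
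\end{lem}
\begin{proof}
The conditions on $(v^U)_{U\neq\emptyset}$ are homogeneous and do not involve $v^\emptyset$. By the Lang--Nishimura lemma, they have a non-zero solution over $k_0$. We may assume that its coordinates are polynomials in the $\tau_i$, $i\in T$, over the field $k_1:=\kappa(\tau_i:i\notin T)$. Fix a monomial order. For $U\ne\emptyset$ with $v^U\ne0$, let $\mu_U$ be the least monomial which occurs in $v^U$, and let $z^U\in V_J\otimes k_1$ be its coefficient.

The monomials $\tau^U\mu_U^2$ are pairwise distinct, because their exponents differ modulo $2$. Choose $U$ for which this monomial is least. Its coefficient in $\sum_{U'\ne\emptyset}\tau^{U'}m_S(v^{U'},v^{U'})$ is $m_S(z^U,z^U)$. Hence $z^U$ satisfies the quadratic $Z$-equations, and it clearly satisfies the linear ones. So $Z(k_1)\ne\emptyset$. As $k_1$ is purely transcendental over $\kappa(x)$, the Lang--Nishimura lemma gives the result.
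\end{proof}

\subsection{An isolated point in the special fibre}

\begin{prop}\label{negative}
Let $F$ be a finite extension of $\Q_2$ with residue field $\kappa$. If $Z(\kappa(x))=\emptyset$, then $X_F$ is not retract rational.
\end{prop}
\begin{proof}
Using the pair $(\langle1\rangle,\pi)$ to eliminate $y$, we view \eqref{similitude} as a set of homogeneous quadratic equations in $f$. These equations define a closed subscheme of the product over $\Lambda$ of the projective spaces $\P(H(\sS_i))$. Choose bases of the $H(\sS_i)$, and let $\sX$ be the closure of this subscheme in the corresponding product of projective spaces over $(\P^1_\Z)^N\supset\Spec(\Lambda)$. Then $\sX$ is projective over $\Z$, and there is a morphism $X\to\sX_\Q$. A point of $\sX$ above $\Spec(\Lambda)$ still satisfies \eqref{similitude} for every $\sS_i$.

Let $K:=F(Y^N)$, and let $\mathfrak o\subset K$ be the local ring at the generic point of the special fibre of $Y^N$ over the integers of $F$. It is a discrete valuation ring with residue field $k:=\kappa(Y^N)$. For $0\le i<N$, let $s^i=(s^i_0:s^i_1:s^i_2:s^i_3)\in Y(\mathfrak o)$ be the $i$-th projection. We make $\mathfrak o$ a $\Lambda$-algebra by $\tau_i\mapsto s^i_0/s^i_1$. By \S\ref{quintic}, $k$ is the function field over $\kappa(\tau_0,\dots,\tau_{N-1})$ of a product of smooth curves with rational points. In particular, the $\tau_i$ are $2$-independent in $k$.

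The point $(s^i_1:s^i_2:s^i_3)$ lies on the curve $C$ with parameter $\tau_i$. By Proposition \ref{circuit}, it gives a solution $v_i^\emptyset$ over $\mathfrak o$ of the $C$-equations of $\sS_i$, whose reduction is non-zero. Setting $v_i^U=0$ for $U\ne\emptyset$, we obtain an admissible vector $v_i$ for $\sS_i$. Its length is a unit, by $2$-independence. The $f(v_i)$ therefore define a point $P\in X(K)$. Let $\overline P\in\sX(k)$ be its reduction.

\smallskip
\emph{We claim that every $k$-morphism $\gamma:\P^1_k\to\sX_k$ with $\gamma(0)=\overline P$ is constant.} Let $u$ be the coordinate on $\P^1_k$, and let $\tau_i(u)\in k(u)$ be the parameters of $\gamma$. They are regular at $u=0$, with values $\tau_i$. They are $2$-independent in $k(u)$. Indeed, a non-trivial relation $\sum_Sa_S(u)^2\tau(u)^S=0$ could be scaled so that the $a_S$ are regular and not all zero at $u=0$, and then evaluated there.

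By Lemma \ref{unique}, the $i$-th projective component of $\gamma$ is $f(v_i(u))$ for a non-zero admissible vector $v_i(u)$. We scale it to be regular and non-zero at $u=0$. Its value there is then proportional to the reduction of $v_i$. In particular $v_i(u)^\emptyset\ne0$, and this vector comes from a $k(u)$-point of the curve $C$ with parameter $\tau_i(u)$. The image of that point in $Y$ is a morphism $\P^1_k\to Y_k$ which sends $0$ to the reduction of $s^i$. It is constant by Lemma \ref{rigid}. Hence $\tau_i(u)=\tau_i$, and the line spanned by $v_i(u)^\emptyset$ is constant.

As this holds for every $i$, all the parameters are constant. We may now apply Lemma \ref{leading} to the field $k(u)$ and to each $\sS_i$. Since $Z(\kappa(x))=\emptyset$, it gives $v_i(u)^U=0$ for all $i$ and all $U\ne\emptyset$. This proves the claim.

\smallskip
Thus $\overline P$ is $R$-equivalent to no other point of $\sX(k)$. Suppose that $X_F$ is retract rational. It then has an $F$-point $P'$. By Lemmas \ref{Rtrivial} and \ref{specialisation}, the reduction of $P'$ in $\sX(k)$ is $R$-equivalent to $\overline P$, hence equal to it. This is absurd, since its parameters lie in $\P^1(\kappa)$ while those of $\overline P$ are transcendental over $\kappa$.
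\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $G$ is provided by Proposition \ref{group}, and (ii) follows from Proposition \ref{negative}.

Write $\tau=(\tau_0,\dots,\tau_{N-1})$. For any field $F$ of characteristic $0$, the form $\pi_J$ is anisotropic over $F(\tau)$, since its entries are distinct square-free monomials. If $Z(F(x))\ne\emptyset$, then Proposition \ref{positive} applies to each $\sS_i$. The generic fibre of $X_F\to\A^N_F$ is then a product of rational varieties, which proves (i).

For (iii), let $L$ be a field of characteristic $0$. We omit the coefficients $\mmu_n^{\otimes j}$. Unramified cohomology is a stable birational invariant \cite[Proposition 1.2]{CTO}, and is preserved by restriction and corestriction. Considering the extension $L(x_g:g\in G)$ of $L(G)$, we see that $\rmH^i(L)\to\rmH^i_\nr(L(X)/L)$ is injective and that its cokernel is killed by $|G|$, a power of $2$.

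By hypothesis, there is an extension $K$ of $L(\tau)$ of odd degree $d$ over which the $N$ copies of $Z$ used in the $\sS_i$ all have points. The forms $\pi_J$ remain anisotropic over $K$, by Springer's theorem. By Proposition \ref{positive}, the field $K':=K\otimes_{L(\tau)}L(X)$ is purely transcendental over $K$. Hence the restriction to $K'$ of any $\alpha\in\rmH^i_\nr(L(X)/L)$ comes from some $\beta\in\rmH^i_\nr(K/L)$. Taking corestrictions, we find that $d\alpha$ comes from $\rmH^i_\nr(L(\tau)/L)=\rmH^i(L)$. The cokernel is thus also killed by $d$, so it vanishes.
\end{proof}

\section{A Diophantine problem in mixed characteristic}\label{sectiondiophantine}

Let $\sO:=\Z[(1+\sqrt{-7})/2]$. A \emph{Diophantine system} $\sP$ is a finite set of equations of the shapes $a_i=1$, $a_i+a_j=a_l$ and $a_ia_j=a_l$. We call it \emph{solvable} if it has a solution in $\sO$. In this section, $x=(x_1,x_2)$ and we treat two cases in parallel:
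\[\text{(I)}\quad F_0=\overline\Q\cap\R,\ \ \kappa=\overline{\F}_2;\qquad\qquad\text{(II)}\quad F_0=\Q,\ \ \kappa=\F_{2^d}\ \text{with $d$ even}.\]

\begin{thm}\label{diophantine}
In each case, there is an algorithm which attaches to every Diophantine system $\sP$ a projective scheme $Z$ over $\Z[x]$ such that:
\begin{enumerate}
\item[(i)] if $\sP$ is solvable, then $Z(F_0(x))\ne\emptyset$;
\item[(ii)] if $Z(\kappa(x))\ne\emptyset$, then $\sP$ is solvable;
\item[(iii)] $Z$ has a point over an extension of $\Q(x)$ of odd degree.
\end{enumerate}
\end{thm}

\subsection{An elliptic curve and a cubic form} Let $E$ be the elliptic curve $X_0(49)$, with equation
\[\eta^2+\xi\eta=\xi^3-\xi^2-2\xi-1\]
and origin $O$. It has discriminant $-7^3$ and complex multiplication by $\sO$, defined over $\Q(\sqrt{-7})$. As $2$ splits in $\sO$, its reduction modulo $2$ is ordinary, again with endomorphism ring $\sO$. One checks that $|E(\F_2)|=2$, whence $|E(\F_4)|=8$. We consider the functions
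\[f:=\xi-2,\qquad g:=\frac{\xi^2+\xi+1}{(\xi-1)^2}.\]
The zeros and poles of $f$ lie in $E[2]$, and those of $g$ satisfy $\xi^3=1$. The $2$-division polynomial $(\xi-2)(4\xi^2+5\xi+2)$ takes the value $-11$ at $1$ and the value $(\omega-2)^2$ at a primitive cube root of unity $\omega$. Therefore:
\begin{equation}\label{disjoint}\text{over $\Z[1/77]$, the zeros and poles of $g$ are disjoint from $E[2]$.}\end{equation}

Put $d=2$ in case (I). Let $\alpha$ be a primitive root of unity of order $2^d-1$, and let $F_1:=\Q(\sqrt{-7},\alpha)$. This field contains $\omega$. By weak approximation, choose $\beta\in F_1^*$ which is a cube at the places above $2$, and such that $\beta/\alpha$ is a cube at the places above $3$, $7$ and $11$. Let $F':=F_1(\beta^{1/3})$. Then:
\begin{itemize}
\item $F'$ is totally imaginary, and $\alpha$ is a cube at its places above $3$, $7$ and $11$;
\item $F'$ is unramified at $2$, with residue fields $\F_{2^d}$, in which $\alpha$ is not a cube.
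\end{itemize}

Let $\Omega\subset E\times E$ be the open subscheme of pairs $(Q,Q')$ such that $f$ is invertible at $Q$ and $g$ is invertible at $Q'$. Writing $f$ for $f(Q)$ and $g$ for $g(Q')$, we define a cubic form $\Theta_{Q,Q'}$ and an integer $h$ by
\begin{align*}
\text{(I)}&&\Theta_{Q,Q'}&:=w_0^3+fw_1^3+gw_2^3+fgw_3^3,&h&:=1;\\
\text{(II)}&&\Theta_{Q,Q'}&:=\Nrd(w)-gw_0^3,&h&:=|E(\kappa)|.
\end{align*}
Here $\Nrd$ is the reduced norm of the symbol algebra $(\alpha,f)_\omega$ of degree $3$. It is a cubic form in nine variables, with coefficients in $\Z[\alpha,f]$.

The next two lemmas show that $\Theta$ tests linear dependence. We use a cubic form because its anisotropy must survive inseparable isogenies in characteristic $2$.

\begin{lem}\label{isotropic}
Let $L=\overline\Q(E)$ in case \textup{(I)} and $L=F'(E)$ in case \textup{(II)}. Let $Q\in E(L)$ be the generic point and let $a\in\sO$. Then $(Q,aQ)\in\Omega(L)$, and $\Theta_{Q,aQ}$ has a non-trivial zero over $L$.
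\end{lem}
\begin{proof}
The point $aQ$ is either non-constant or equal to $O$, and $g(O)=1$. This gives the first assertion. In case (I), the second is Tsen's theorem.

In case (II), a theorem of Merkurjev and Suslin \cite[Theorem 12.2]{MS} says that $g(aQ)$ is a reduced norm from $(\alpha,f(Q))_\omega$ if and only if the symbol
\[\sigma:=(\alpha)\smile(f(Q))\smile(g(aQ))\in\rmH^3(L,\Z/3)\]
vanishes. We use two theorems of Kato. First, a class in $\rmH^3(F'(E),\Z/3)$ vanishes if it vanishes over $F'_v(E)$ for every place $v$ of $F'$ \cite[Theorem 0.8]{kato}. Second, if $v\nmid3$ is a finite place of good reduction, then a class in $\rmH^3(F'_v(E),\Z/3)$ vanishes if its residues at all closed points of $E_{F'_v}$ do. Indeed, by \cite[Proposition 5.2]{kato}, such classes form a group isomorphic to the $3$-torsion of the Brauer group of the special fibre, which is zero.

If $v$ is infinite or divides $3\cdot7\cdot11$, then $\alpha$ is a cube in $F'_v$, and $\sigma$ vanishes over $F'_v(E)$. Let $v$ be any other place, and let $P$ be a closed point of $E_{F'_v}$. If $P$ is a zero or a pole of $f$, then $aP\in E[2]$, so $g(aP)$ is a unit by \eqref{disjoint}. If $aP$ is a zero or a pole of $g$, then \eqref{disjoint} shows that the reduction of $P$ is not in $E[2]$, so $f(P)$ is a unit. Every residue of $\sigma$ is thus a multiple of a symbol of two units, over a local field of residue characteristic different from $3$. Such a symbol is zero.
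\end{proof}

Let $k:=\kappa(E\times E)$, and let $P_1,P_2\in E(k)$ be the two projections. The group $E(k)/E(\kappa)=\Hom_\kappa(E\times E,E)$ is contained in the free module $\sO P_1\oplus\sO P_2$. We call two points of $E(k)$ \emph{independent} if their classes in this module are linearly independent.

\begin{lem}\label{anisotropic}
If $Q,Q'\in E(k)$ are independent, then $(hQ,hQ')\in\Omega(k)$ and $\Theta_{hQ,hQ'}$ has no non-trivial zero over $k$.
\end{lem}
\begin{proof}
The morphism $\varphi:=(hQ,hQ'):E^2\to E^2$ is an isogeny followed by a translation. It is dominant, whence the first assertion. In case (II), it is an isogeny by the choice of $h$.

Choose $R\in E(\F_4)$ with $\xi(R)=1$. The function $f$ has a double pole at $O$, and $g$ has a double pole at $R$. We choose a closed point $z\in\varphi^{-1}(O,R)$ whose degree over $\kappa$ is a power of $2$. There is nothing to check in case (I). In case (II), the point $(O,R)$ is $2$-primary, since $|E(\F_4)|=8$. It therefore has a $2$-primary preimage. The Galois group acts on $E(\overline\F_2)[2^\infty]\simeq\Q_2/\Z_2$ through the pro-$2$-group $\Z_2^*$, so this preimage will do.

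Write $\varphi$ as a purely inseparable morphism $E^2\to A$ followed by an \'etale morphism $A\to E^2$. The complete local ring of $A$ at the image of $z$ is $\kappa(z)[[t_1,t_2]]$, where $t_1$ and $t_2$ are uniformisers of $E$ at $O$ and $R$. Restrict its lexicographic valuation to $\kappa(A)$, and extend the result to $k$. We obtain a valuation $\nu$ on $k$ with residue field $\kappa(z)$, whose value group $\Gamma$ contains $\Z^2$ with index a power of $2$. Writing $f$ and $g$ for $f(hQ)$ and $g(hQ')$, we have $\nu(f)=(-2,0)$ and $\nu(g)=(0,-2)$. These values are linearly independent in $\Gamma/3\Gamma$. In case (I), the non-zero terms of $\Theta$ thus have distinct valuations, and we are done.

In case (II), $\alpha$ is not a cube in $\kappa(z)$. So $\nu$ extends uniquely to $k':=k(\alpha^{1/3})$, with the same value group. Write a non-zero element of the symbol algebra as $w=u_0+u_1j+u_2j^2$, with $u_i\in k'$ and $j^3=f$. Then
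\[\Nrd(w)=\mathrm N_{k'/k}(u_0)+f\,\mathrm N_{k'/k}(u_1)+f^2\,\mathrm N_{k'/k}(u_2)-f\,\mathrm{Tr}_{k'/k}(u_0u_1'u_2''),\]
where $u_1'$ and $u_2''$ are conjugates of $u_1$ and $u_2$. Among the first three terms, those which are non-zero have distinct valuations. The valuation of the last term is at least the mean of these three valuations, hence exceeds their minimum. Thus $\Nrd(w)$ is non-zero, and its valuation lies in $3\Gamma+\Z\nu(f)$. As this group does not contain $\nu(g)$, we cannot have $\Nrd(w)=gw_0^3$.
\end{proof}

\subsection{Proof of Theorem \ref{diophantine}} Let $B$ be the localisation of $\Z[x_1,x_2]$ at the prime ideal $(2)$. Let $B'$ be obtained by tensoring $B$ with the ring of integers of $F'$, and adjoining the ordinates of two points $P_1$ and $P_2$ of $E$ with abscissae $x_1$ and $x_2$. Then $B'$ is finite \'etale over $B$, since $F'$ is unramified at $2$ and $\xi:E\to\P^1$ is separable in characteristic $2$. We have $B'\otimes_B\Q(x)=F'(E\times E)$, and $B'\otimes_B\kappa(x)$ is a product of copies of $k$. In case (I), $B'\otimes_BF_0(x)$ is a product of copies of $\overline\Q(E\times E)$.

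Over $B'$, the equation $\Theta=0$ defines a family of projective cubic hypersurfaces over $\Omega$. Let $\mathscr W\to E\times E$ be its closure, which is a projective morphism.

To each unknown $a_i$ of $\sP$, we attach two unknown points $A_i$ and $A_i'$ of $E$. We call \emph{test pairs} the following pairs of points:
\begin{align*}
&(P_1,A_i),\quad(P_2,A'_i),\quad(P_1+P_2,A_i+A'_i)&&\text{for each unknown $a_i$;}\\
&(P_1,A'_i-P_2)&&\text{for each equation $a_i=1$;}\\
&(P_1,A'_i+A'_j-A'_l)&&\text{for each equation $a_i+a_j=a_l$;}\\
&(P_1+A'_i,A_j+A'_l)&&\text{for each equation $a_ia_j=a_l$.}
\end{align*}
Let $Z'$ be the projective $B'$-scheme which parametrises the $A_i$ and $A_i'$ together with, for each test pair $(Q,Q')$, a point of $\mathscr W$ above $(hQ,hQ')$. Its Weil restriction to $B$ is projective, since $B'$ is finite \'etale over $B$.

This Weil restriction is a fibre product of copies of finitely many fixed projective schemes along fixed morphisms. Its equations can therefore be computed from $\sP$, using Segre embeddings. Clearing denominators, which are units of $B$, we obtain a projective scheme $Z$ over $\Z[x]$ such that
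\[Z(L)=Z'(B'\otimes_BL)\qquad\text{for every field $L$ over $B$.}\]

(i) Given a solution $(a_i)$ of $\sP$, put $A_i=a_iP_1$ and $A_i'=a_iP_2$. Each test pair is then of the form $(Q,aQ)$, with $Q$ non-constant and $a\in\sO$. Pulling back the zero given by Lemma \ref{isotropic} along $hQ:E\times E\to E$, we obtain the required point of $\mathscr W$.

(ii) A point of $Z(\kappa(x))$ gives a point of $Z'(k)$. By Lemma \ref{anisotropic}, none of its test pairs is independent. The first line of test pairs shows that, modulo $E(\kappa)$, we have $A_i=a_iP_1$ and $A_i'=a_iP_2$ for one and the same $a_i\in\sO$. The determinants of the other test pairs are then $a_i-1$, $a_i+a_j-a_l$ and $a_l-a_ia_j$. They vanish, so $(a_i)$ is a solution of $\sP$.

(iii) Let $L$ be the field fixed by a $2$-Sylow subgroup of the absolute Galois group of $\Q(x)$. The factors of $B'\otimes_BL$ have no extension of degree $3$, so every cubic form in at least two variables over them has a non-trivial zero. Take $A_i=A_i'=O$ for all $i$. Then $(hQ,hQ')$ lies in $\Omega$ for every test pair, so $Z(L)\ne\emptyset$. Finally, $L$ is a union of extensions of $\Q(x)$ of odd degree. \qed

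\section{Undecidability of Noether's problem}

\begin{thm}\label{undecidable}
Let $F$ be a field of characteristic $0$ which is finitely generated over $\Q$, real closed or algebraically closed. From a Turing machine $\mathsf M$, one can compute a subgroup $G$ of a finite power of $D_8$ with universally trivial unramified cohomology in all degrees, such that $F(G)$ is rational if $\mathsf M$ halts and is not retract rational otherwise.
\end{thm}
\begin{proof}
Every recursively enumerable set of integers is Diophantine \cite{matiyasevich}, and $\Z$ is Diophantine in $\sO$ by a theorem of Denef \cite{denef}. We may use integer coefficients in the latter statement, since a generator of $\sO$ is defined up to conjugation by its minimal polynomial. We can therefore compute a Diophantine system $\sP$ which is solvable if and only if $\mathsf M$ halts.

If $F$ is real closed or algebraically closed, we place ourselves in case (I). If $F$ is finitely generated, we fix an embedding of $F$ into a finite extension of $\Q_2$. We then place ourselves in case (II), with $d$ such that $\kappa$ contains the residue field of this extension. In both cases, $F$ contains a copy of $F_0$. Let $Z$ be attached to $\sP$ by Theorem \ref{diophantine}, and let $G$ be attached to $Z$ by Theorem \ref{main}. The assertion on unramified cohomology follows from part (iii) of these two theorems.

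If $\mathsf M$ halts, then $Z(F(x))\ne\emptyset$, so $F(G)$ is rational.

Conversely, suppose that $F(G)$ is retract rational. Then so is $L(G)$ for some finite extension $L$ of $\Q_2$ whose residue field is contained in $\kappa$. This is clear in case (II). In case (I), descend to a finitely generated subfield of $F$ and embed it into a finite extension of $\Q_2$. Theorem \ref{main} now gives $Z(\kappa(x))\ne\emptyset$. Hence $\sP$ is solvable and $\mathsf M$ halts.
\end{proof}

Corollary \ref{introcor} follows, since each property listed there is implied by rationality and implies retract rationality.

\begin{cor}\label{consequences}
\textup{(i)} There is a finite $2$-group $G$ such that, if \textup{ZFC} is consistent, then $\Q(G)$ is not rational and \textup{ZFC} does not prove this. The same holds over $\C$.

\textup{(ii)} There is no computable function $b$ such that, whenever $\C(G)$ is rational, it is generated by $|G|$ rational functions of degree at most $b(|G|)$ in the $x_g$.
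\end{cor}
\begin{proof}
For (i), apply Theorem \ref{undecidable} to a machine which searches for a contradiction in ZFC. Then ZFC proves that the field of invariants is rational if and only if ZFC is inconsistent. G\"odel's second incompleteness theorem gives the result.

For (ii), note that $|G|$ invariant rational functions generate $\C(G)$ if and only if the rational self-map of $\A^{|G|}$ which they define has degree $|G|$. For functions of bounded degree, this is a first-order condition on their coefficients. As the theory of algebraically closed fields of characteristic $0$ is decidable, a computable bound would contradict Corollary \ref{introcor}.
\end{proof}

\begin{rmk}
The proof of Proposition \ref{negative} needs a valuation of residue characteristic $2$ on the base field. Our method therefore says nothing about Noether's problem in positive characteristic. It would also be interesting to know whether the problem remains undecidable for groups of odd order.
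\end{rmk}

\end{document}
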